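\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}

\title[Exact persistence asymptotics in Gaussian environment]{Exact persistence asymptotics for random walks and branching processes in correlated Gaussian environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk in a Gaussian potential with stationary increments whose variance is regularly varying of index $2H$. Aurzada, Devulder, Guillotin-Plantard and P\`ene determined its persistence probability up to slowly varying factors, for $H\ge1/2$ and non-negative, regularly varying correlations. We give an asymptotic equivalent, for every $H\in(0,1)$ and with no further condition on the correlations. We do the same for the total size, the maximum size and the extinction time of the associated branching process. The method also shows that fractional Brownian motion stays below $1$ until time $T$ with probability asymptotic to $c_HT^{-(1-H)}$, which is new for $H>1/2$.
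\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random walks in correlated random environment}
Let $(X_i)_{i\in\ZZ}$ be a centered stationary Gaussian sequence on a probability space $(\Omega,\mathcal F,P)$, and put $\omega_i:=1/(1+e^{X_i})$. For a fixed environment $\omega$, let $S=(S_n)_{n\ge0}$ be the Markov chain started at $0$ that steps from $i$ to $i+1$ with probability $\omega_i$, and to $i-1$ otherwise. Its law $P_\omega$ is the \emph{quenched law}, and $\PP:=\int P_\omega\,dP$ is the \emph{annealed law}. The \emph{potential} $V$ is given by $V(0):=0$ and $V(k)-V(k-1):=X_k$ for $k\in\ZZ$. The only assumption of this paper is that
\begin{equation}\label{hyp}
\sigma_n^2:=\Var V(n)=n^{2H}\ell(n)
\end{equation}
for some $H\in(0,1)$ and some function $\ell$ slowly varying at infinity. The basic example is $V=B_H$, the fractional Brownian motion of Hurst index $H$. We write
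\[
b(h):=\min\{n\ge1:\ \sigma_n\ge h\}.
\]
This function is regularly varying of index $1/H$, and $\sigma_{b(h)}\sim h$.

Let $\tau(-1)$ be the first time at which $S$ visits $-1$. We study the persistence probability $\PP[\tau(-1)>N]$. For independent $X_i$, Afanasyev \cite{Afa} proved that it is equivalent to $c/\log N$. The correlated model was considered in statistical physics by Oshanin, Rosso and Schehr \cite{ORS}. Aurzada, Devulder, Guillotin-Plantard and P\`ene \cite[Theorem 1]{ADGP} assumed that $H\ge1/2$ and that $E[X_0X_n]$ is non-negative and regularly varying of index $2H-2$. They showed that $\PP[\tau(-1)>N]$ equals $(\log N)^{-(1-H)/H}$ up to a factor lying between two slowly varying functions of $\log N$. When $V=B_H$, their factor lies between $e^{-c\sqrt{\log\log N}}$ and $(\log\log N)^c$. As far as we know, these bounds have not been improved since.

Our results involve three constants, two of which depend only on $H$. For $c>0$ and $f\in C[0,A]$, the \emph{downward truncated variation} of \L ochowski \cite{Loch} is
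\[
D^c(f;A):=\sup\sum_{i=1}^r\big(f(t_i)-f(t_i')-c\big),
\]
where the supremum is over $r\ge0$ and $0\le t_1<t_1'\le t_2<\dots\le t_r<t_r'\le A$. We set
\[
\kappa_H:=E\Big[\max_{[0,1]}B_H\Big],\qquad
\gamma_H:=\lim_{A\to\infty}\frac1A\,E\big[D^1(B_H;A)\big].
\]
We shall see that the limit exists in $(0,\infty)$. A closely related constant governs the level crossings of $B_H$, see \cite{DLMP}.

The third constant depends on the whole law of $X$. Put
\[
W_n:=\sum_{k=0}^ne^{V(k)},\qquad q_n:=E\Big[\frac1{W_n}\Big],\qquad d\mu_n:=\frac{dP}{q_nW_n}.
\]
We shall prove that the law of $(V(k))_{k\ge1}$ under $\mu_n$ converges to a law $\mu_\infty$, under which $W_\infty<\infty$ almost surely. Writing $\mu[\,\cdot\,]$ for the expectation under a measure $\mu$, we define $\theta\in(0,1)$ by
\begin{equation}\label{theta}
\frac1\theta:=\mu_\infty\Big[W_\infty\log\frac{W_\infty}{W_\infty-1}\Big].
\end{equation}

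\begin{thm}\label{walk}
Assume \eqref{hyp} with $H\in(0,1)$. Then, as $N\to\infty$,
\[
\PP\Big[\min_{k=1,\dots,N}S_k>-1\Big]=\PP[\tau(-1)>N]\sim\theta\,\gamma_H\,\frac{\log N}{b(\log N)}.
\]
In particular, if $V=B_H$, this probability is equivalent to $\theta\gamma_H(\log N)^{-(1-H)/H}$.
\end{thm}

\subsection{Branching processes in random environment}
Let $Z_0:=1$, and for $n\ge1$ let $Z_n$ count the steps of $S$ from $n-1$ to $n$ before time $\tau(-1)$. Under $P_\omega$, the process $Z$ is a branching process in which the offspring law of generation $n$ is geometric on $\{0,1,\dots\}$ with mean $e^{-X_n}$. Moreover $\tau(-1)=2\sum_{j\ge0}Z_j-1$; see \cite[Section 1.2]{ADGP}. Let $\mathcal T:=\inf\{n\ge1:Z_n=0\}$.

\begin{thm}[Total and maximum population size]\label{size}
Assume \eqref{hyp}. Then, as $N\to\infty$,
\[
\PP\Big[\sum_{j\ge0}Z_j>N\Big]\sim\PP\Big[\sup_{j\ge0}Z_j>N\Big]\sim\theta\,\gamma_H\,\frac{\log N}{b(\log N)}.
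\]
\end{thm}

\begin{thm}[Extinction time]\label{time}
Assume \eqref{hyp}. Then, as $n\to\infty$,
\[
\PP[\mathcal T>n]\sim\theta\,H\kappa_H\,n^{-(1-H)}\sqrt{\ell(n)}.
\]
\end{thm}

The estimates of \cite{ADGP} for the two population sizes have the same error factors as the estimate for the walk. For the extinction time, the upper bound of \cite{ADGP} has the right order, and the lower bound loses a power of $\log n$. Chen and Guillotin-Plantard \cite{CG} extended such estimates to more general offspring laws in positively associated environments, with losses of the same kind. We treat only the geometric laws that come from the walk.

\medskip
\noindent{\bf Remark.} We have no closed formula for $\theta$. Since the same $\theta$ occurs in Theorems \ref{walk}--\ref{time}, the ratio of any two of the constants depends only on $H$.

\subsection{Persistence of the potential}
The method applies to $V$ itself.

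\begin{thm}\label{pot}
\textup{(i)} Assume \eqref{hyp}. For every $x\in\RR$ there is $c(x)\in(0,\infty)$ such that
\[
P\Big[\max_{1\le k\le n}V(k)\le x\Big]\sim c(x)\,n^{-(1-H)}\sqrt{\ell(n)}\qquad\text{as }n\to\infty.
\]
\textup{(ii)} For every $H\in(0,1)$ there is $c_H\in(0,\infty)$ such that
\[
P\Big[\max_{[0,T]}B_H\le1\Big]\sim c_H\,T^{-(1-H)}\qquad\text{as }T\to\infty.
\]
\end{thm}

The exponent in (ii) is due to Molchan \cite{Mol}, and the error terms were reduced in \cite{Aur,AGPP,PR}. For $H>1/2$, the bounds of \cite{AGPP} differ by a factor $(\log T)^{1/(2H)}$. For non-negative correlations, the bounds of \cite[Theorem 11]{AGPP} for (i) differ by a factor $\sqrt{\log n}$. M\"onch \cite{Mon} recently proved (ii) for $H<1/2$. Like us, he obtains the constant by combining Molchan's exponential functional with a local limit law. He constructs that law by monotonicity, using the sign pattern of the inverse covariance matrix of $B_H$ for $H<1/2$. No such structure is available under \eqref{hyp}.

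Our main task is to prove that $\mu_n$ converges, and for this we rely on the convexity of $\log W_n$. We first show that the force with which the weight $1/W_n$ pushes $V$ downwards is of order at most $1/\sigma_m$ on $[m,2m]$. We then couple $\mu_n$ and $\mu_{n'}$ by F\"ollmer's drift \cite{Fol,Leh}, and test the monotonicity of $\nabla\log W_n$ against a cut-off that is linear in $\log k$.

\medskip
We shall use two facts about a centered, possibly degenerate, Gaussian vector $G$ of finite dimension. By Pr\'ekopa's theorem \cite{Pre}, if $f(v,t)$ is log-concave, then so is $t\mapsto E[f(G,t)]$. By Harg\'e's inequality \cite[Theorem 1.1]{Har}, if $\mu$ is a probability measure whose density with respect to $P$ is a log-concave function of $G$, then
\begin{equation}\label{harge}
\mu\big[g(G-\mu[G])\big]\le E[g(G)]\qquad\text{for every convex function }g.
\end{equation}
Standard facts on regular variation are taken from \cite{BGT}.

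Section \ref{sec:env} deals with the measures $\mu_n$. Theorem \ref{time} is proved in Section \ref{sec:time}, Theorems \ref{walk} and \ref{size} in Section \ref{sec:walk}, and Theorem \ref{pot} in Section \ref{sec:pot}.

\section{The environment conditioned on survival}\label{sec:env}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on the law of $X$ and on the parameters indicated. We write
\[
I_j:=\{2^j,\dots,2^{j+1}-1\},\qquad s_j:=\sigma_{2^j},\qquad K(k,l):=E[V(k)V(l)].
\]
For a finitely supported sequence $u$, we put $u(I):=\sum_{k\in I}u_k$ and $(Ku)(k):=\sum_lK(k,l)u_l$.

\subsection{Covariance estimates}
If $\sigma_k=0$ for some $k\ge1$, then $\sigma_{jk}=0$ for all $j$, contrary to \eqref{hyp}. So $\sigma_k>0$, and Potter's bounds give
\begin{equation}\label{potter}
c\,(l/k)^{H/2}\le\sigma_l/\sigma_k\le C\,(l/k)^{(1+H)/2},\qquad1\le k\le l.
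\end{equation}
Interpolate $V$ linearly and put $V^{(n)}(t):=V(nt)/\sigma_n$. By \eqref{potter}, $\|V^{(n)}(t)-V^{(n)}(s)\|_2\le C_A|t-s|^{H/2}$ on $[0,A]$. By Kolmogorov's criterion, the $(H/4)$-H\"older norms of $V^{(n)}$ on $[0,A]$ are bounded in every $L^p$. Since the covariances converge, $V^{(n)}$ tends in law to $B_H$ in $C[0,A]$. In particular,
\begin{equation}\label{maxV}
\Big\|\max_{0\le k\le n}|V(k)|\Big\|_p\le C_p\sigma_n,\qquad E\Big[\max_{0\le k\le n}V(k)\Big]\sim\kappa_H\sigma_n.
\end{equation}

\begin{lem}\label{cov}
\textup{(i)} Let $\delta:=\min(H,1-H)/4$. If $\Delta,\Delta'$ are increments of $V$ over any two integer intervals of lengths $1\le k\le l$, then
\[
|E[\Delta\Delta']|\le C\sigma_k\sigma_l(k/l)^\delta.
\]
\textup{(ii)} For $m\ge1$, let $L_m:=V(m)+V(-m)$. Then $E[L_mV(k)]\ge0$ for all $k\ge1$, and $E[L_mV(k)]\ge c\sigma_m^2$ for $m\le k\le2m$.
\end{lem}

\begin{proof}
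(i) Let $r:=\lfloor\sqrt{l/k}\rfloor$. For $0\le i<r$, let $\Delta_i,\Delta_i'$ be the increments over the two intervals translated by $ik$. Then $E[\Delta_i\Delta_i']=E[\Delta\Delta']$ and $\|\Delta_i'-\Delta'\|_2\le C\sigma_{rk}$. Also $\sum_i\Delta_i$ is an increment over an interval of length $rk$. Summing over $i$ gives
\[
r\,|E[\Delta\Delta']|\le\sigma_{rk}\sigma_l+Cr\sigma_k\sigma_{rk}.
\]
By \eqref{potter}, the correlation of $\Delta$ and $\Delta'$ is at most $Cr^{-(1-H)/2}+C(rk/l)^{H/2}\le C(k/l)^\delta$ in absolute value.

(ii) Expanding the covariances, we find
\[
E[L_mV(k)]=\sigma_k^2+\sigma_m^2-\tfrac12\sigma_{k+m}^2-\tfrac12\sigma_{|k-m|}^2=\tfrac12\Var\big(V(k+m)-V(k)-V(m)\big).
\]
If this variance vanished, $a\mapsto V(a+k)-V(a)$ would be $m$-periodic by stationarity. We would then have $V(jkm)=jV(km)$ for all $j$, which contradicts $H<1$. So it is positive for all $k,m\ge1$. As $m\to\infty$, the ratio $E[L_mV(k)]/\sigma_m^2$ differs by $o(1)$, uniformly in $t=k/m\in[1,2]$, from
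\[
1+t^{2H}-\tfrac12(t+1)^{2H}-\tfrac12(t-1)^{2H}\ \ge\ 1+t^{2H}-(1+t^2)^H>0.\qedhere
\]
\end{proof}

The next lemma is a form of the IMS localization formula for Schr\"odinger operators.

\begin{lem}\label{ims}
Let $(u_j)_{j\ge0}$ be vectors, all but finitely many zero, in a real space with a positive semi-definite inner product. Assume that $|\langle u_i,u_j\rangle|\le a^22^{-\delta|i-j|}$, and put $u:=\sum_ju_j$. Let $J\ge1$, and let $(\chi_j)_{j\ge0}$ vanish outside an interval of length $2J$ and satisfy $|\chi_{j+1}-\chi_j|\le1/J$. Then
\[
\Big\|\sum_j\chi_ju_j\Big\|^2\le\sum_j\chi_j^2\langle u_j,u\rangle+\frac{Ca^2}J.
\]
\end{lem}

\begin{proof}
The left-hand side equals $\sum_j\chi_j^2\langle u_j,u\rangle-\frac12\sum_{i,j}(\chi_i-\chi_j)^2\langle u_i,u_j\rangle$. In every non-zero term of the double sum, one index lies in the given interval. So that sum is at most $2(2J+1)a^2J^{-2}\sum_{k\in\ZZ}k^22^{-\delta|k|}$ in absolute value.
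\end{proof}

\subsection{Repulsion by a wall}
We need a family of measures larger than $(\mu_n)$. Let $n\ge1$, $\beta\ge1$ and $M\ge1$. Let $(x_k)_{k\ge1}$ and $(\lambda_k)_{k\ge1}$ be real sequences, the second finitely supported, with
\begin{equation}\label{adm}
x_k\ge-M\sigma_k\quad\text{for all }k,\qquad\sum_k|\lambda_k|\sigma_k\le M.
\end{equation}
Define a convex function $U$ and a probability measure $\mu$ by
\[
U(v):=\log\Big(1+\sum_{k=1}^ne^{\beta(v_k-x_k)}\Big),\qquad d\mu\propto e^{-U(V)+\langle\lambda,V\rangle}\,dP.
\]
Put $\rho_k:=\mu[\partial_kU(V)]\ge0$, so that $\rho_k=0$ for $k>n$. Gaussian integration by parts shows that, for every centered $\xi$ jointly Gaussian with $V$,
\begin{equation}\label{ibp}
\mu[\xi]=\sum_k(\lambda_k-\rho_k)E[\xi V(k)].
\end{equation}

\begin{prop}\label{force}
For all $j\ge0$, $a\in\ZZ$, $r\ge1$ and $p\ge1$,
\begin{align}
\rho(I_j)&\le C/s_j,\label{rho}\\
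\Big\|\max_{0\le k\le r}|V(a+k)-V(a)|\Big\|_{L^p(\mu)}&\le C_p\,\sigma_r.\label{osc}
\end{align}
The constants depend on $M$, but not otherwise on $n,\beta,x,\lambda$.
\end{prop}

\begin{proof}
Put $\bar v_k:=\mu[V(k)]$. We treat separately the sites where $\bar v_k$ is far below the wall and the other sites.

\smallskip
\emph{Step 1: sites far below the wall.} By \eqref{harge} and \eqref{maxV}, there is $C_0$ such that the event
\[
\mathcal A_j:=\Big\{\max_{k\in I_j}|V(k)-\bar v_k|\le C_0s_j\Big\}
\]
has $\mu$-probability at least $1/2$. Choose $C_1$ such that $j\log2+M\sigma_k\le C_1s_j$ for all $j$ and all $k\in I_j$. Let
\[
F_j:=\{k\in I_j:\ k\le n,\ \bar v_k\le-(C_0+C_1+1)s_j\}.
\]
On $\mathcal A_j$, every $k\in F_j$ satisfies $V(k)+s_j-x_k\le-j\log2$. Since $\beta\ge1$ and $|F_j|\le2^j$, we get $U(V+s_j\one_{F_j})\le U(V)+\log2$ on $\mathcal A_j$. By Pr\'ekopa's theorem, the function
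\[
\varphi(t):=-\log\mu\big[e^{U(V)-U(V+t\one_{F_j})}\big]
\]
is convex. We have $\varphi(0)=0$, $\varphi'(0)=\rho(F_j)$ and $\varphi(s_j)\le\log4$. Hence
\begin{equation}\label{far}
s_j\,\rho(F_j)\le\log4.
\end{equation}

\smallskip
\emph{Step 2: the other sites.} Put
\[
u_j:=\sum_{k\in I_j\setminus F_j}\rho_kV(k),\qquad u:=\sum_ju_j,\qquad a:=\max_js_j\,\rho(I_j\setminus F_j),
\]
and let the maximum be attained at $j_*$. By Lemma \ref{cov}(i), $|E[u_iu_j]|\le Ca^22^{-\delta|i-j|}$. For $k\in I_j\setminus F_j$ with $k\le n$, formula \eqref{ibp} gives
\[
E[V(k)u]=-\bar v_k+(K\lambda)(k)-\sum_i\sum_{l\in F_i}K(k,l)\rho_l\le Cs_j.
\]
Here the first term is bounded by the definition of $F_j$, the second by \eqref{adm}, and the third by \eqref{far} and Lemma \ref{cov}(i). Thus $E[u_ju]\le Ca$ for all $j$. We apply Lemma \ref{ims} in $L^2(P)$ with $\chi_j:=(1-|j-j_*|/J)^+$ and obtain
\[
\Big\|\sum_j\chi_ju_j\Big\|_2^2\le CJa+Ca^2/J.
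\]
On the other hand, Lemma \ref{cov}(ii) with $m=2^{j_*}$ gives
\[
2s_{j_*}\Big\|\sum_j\chi_ju_j\Big\|_2\ge E\Big[L_m\sum_j\chi_ju_j\Big]\ge c\,s_{j_*}a.
\]
So $a^2\le CJa+Ca^2/J$, with $C$ independent of $J$. Taking $J\ge2C$ bounds $a$. Together with \eqref{far}, this proves \eqref{rho}.

\smallskip
\emph{Step 3: moments.} Let $\Delta$ be an increment of $V$ over an interval of length $k$. By \eqref{ibp}, \eqref{rho} and Lemma \ref{cov}(i),
\begin{equation}\label{mean}
|\mu[\Delta]|\le M\sigma_k+C\sigma_k\sum_{j\ge0}2^{-\delta|j-\log_2k|}\le C\sigma_k.
\end{equation}
Now \eqref{osc} follows from \eqref{mean}, \eqref{harge} and \eqref{maxV}.
\end{proof}

For $\beta=1$ and $x=0$ we have $U(V)=\log W_n$. We then write $\mu_{n,\lambda}$ for $\mu$, so that $\mu_{n,0}=\mu_n$.

\begin{lem}\label{Wlem}
If $\sum_k|\lambda_k|\sigma_k\le M$ and $1\le m\le n$, then, with $C$ depending on $M$,
\[
\mu_{n,\lambda}\Big[1-\frac{W_m}{W_n}\Big]\le\frac C{\sigma_m},\qquad\mu_{n,\lambda}\big[(\log W_n)^2\big]\le C.
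\]
\end{lem}

\begin{proof}
The first expectation equals $\sum_{k>m}\rho_k$, so its bound follows from \eqref{rho} and \eqref{potter}. Combined with \eqref{osc}, this bound shows that $\log W_n$ is tight under $\mu_{n,\lambda}$, uniformly in $n$ and $\lambda$.

Let $\mathcal E$ be an independent standard exponential variable. Under $\mu_{n,\lambda}$, the non-negative variable $\log W_n+\mathcal E$ has a density proportional to
\[
t\mapsto e^{-t}E\big[e^{\langle\lambda,V\rangle};\ \log W_n\le t\big].
\]
By Pr\'ekopa's theorem, this density is log-concave, and so is the corresponding tail function. The tail equals $1$ at $0$, and by tightness it is at most $1/2$ at some $t_0=t_0(M)$. It is therefore at most $2^{-t/t_0}$ for $t\ge t_0$.
\end{proof}

\subsection{A coupling of two conditioned environments}

\begin{prop}\label{couple}
Let $J\ge1$ and $n,n'\ge4^J$. Let $\lambda,\lambda'$ satisfy the second condition in \eqref{adm} and vanish on $[1,4^J)$. There are random vectors $Y,Y'$ on one probability space, distributed as $(V(k))_{1\le k\le2^J}$ under $\mu_{n,\lambda}$ and $\mu_{n',\lambda'}$ respectively, such that
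\[
\|Y(k)-Y'(k)\|_2\le C\sigma_k\big(J^{-1/2}+(k2^{-J})^\delta\big),\qquad1\le k\le2^J.
\]
The constant $C$ depends on $M$ but not on $J,n,n',\lambda,\lambda'$.
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Let $\Lambda$ be a finite symmetric interval of $\ZZ$ containing $n$, $n'$ and the supports of $\lambda,\lambda'$. Let $(G_t)_{0\le t\le1}$ be a Brownian motion in $\RR^\Lambda$ with $\operatorname{Cov}(G_t)=tK$, and let $(\mathcal G_t)$ be its filtration. Put
\[
\Phi(v):=\log\Big(1+\sum_{k=1}^ne^{v_k}\Big)-\langle\lambda,v\rangle,\qquad\Phi_t(y):=-\log E\big[e^{-\Phi(y+G_1-G_t)}\big].
\]
The first and second derivatives of $\Phi$ are bounded, hence so are those of $\Phi_t$, uniformly in $t$. Therefore
\[
Y_t=G_t-K\int_0^t\nabla\Phi_s(Y_s)\,ds
\]
has a unique strong solution. The process $e^{-\Phi_t(G_t)}$ is a martingale. By Girsanov's theorem, the law of $(Y_t)$ is that of $(G_t)$ reweighted by $e^{-\Phi(G_1)}$ and normalized. Consequently:
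\begin{itemize}
\item $Y_1$ has the law of $V|_\Lambda$ under $\mu_{n,\lambda}$;
\item $Y_t-tY_1$ is centered Gaussian with covariance $t(1-t)K$;
\item $\nabla\Phi_t(Y_t)=E[\nabla\Phi(Y_1)\mid\mathcal G_t]$.
\end{itemize}
Put $W:=\sum_{k=0}^ne^{Y_1(k)}$. Let $\pi_k:=e^{Y_1(k)}/W$ for $0\le k\le n$, and $\pi_k:=0$ otherwise. Let $\eta_t(k):=E[\pi_k\mid\mathcal G_t]\,\one_{\{k\ge1\}}$. Then $\nabla\Phi_t(Y_t)=\eta_t-\lambda$ is a martingale, so that
\begin{equation}\label{drift}
E[Y_1-Y_t\mid\mathcal G_t]=-(1-t)K(\eta_t-\lambda).
\end{equation}
We define $Y_t',W',\pi',\eta_t'$ from $(n',\lambda')$ in the same way, with the same $G$. With $\zeta_t:=(\eta_t-\lambda)-(\eta_t'-\lambda')$, we have
\begin{equation}\label{diff}
Y_1-Y_1'=-\int_0^1K\zeta_t\,dt.
\end{equation}

\smallskip
\emph{Step 2: the size of the drift on each scale.} Let $m=2^j\le n$ and $\alpha_t:=s_j\eta_t(I_j)$. By \eqref{rho}, $E[\alpha_t]\le C$. By Lemma \ref{cov}(ii),
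\[
c\,s_j\alpha_t\le(K\eta_t)(m)+(K\eta_t)(-m).
\]
Writing $Y_1-Y_t=(1-t)Y_1-(Y_t-tY_1)$ and using \eqref{osc}, we get
\[
\|(Y_1-Y_t)(\pm m)\|_3\le Cs_j\sqrt{1-t}.
\]
Since $|(K\lambda)(\pm m)|\le Ms_j$, formula \eqref{drift} yields $\|\alpha_t\|_3\le C(1-t)^{-1/2}$. By the Cauchy--Schwarz inequality,
\[
E[\alpha_t^2]\le E[\alpha_t]^{1/2}E[\alpha_t^3]^{1/2}\le C(1-t)^{-3/4},
\]
which is integrable on $[0,1]$. The same holds for $\eta'$. Hence, for every $j\ge0$,
\begin{equation}\label{zeta}
E\int_0^1\Big(s_j\sum_{k\in I_j}|\zeta_t(k)|\Big)^2dt\le C.
\end{equation}

\smallskip
\emph{Step 3: monotonicity.} For $\RR^\Lambda$-valued processes, consider the inner product
\[
\langle u,v\rangle_*:=E\int_0^1\langle u_t,Kv_t\rangle\,dt.
\]
Let $\zeta^j:=\zeta\one_{I_j}$. By \eqref{zeta} and Lemma \ref{cov}(i), $|\langle\zeta^i,\zeta^j\rangle_*|\le C2^{-\delta|i-j|}$. Put $\chi_j:=\min(1,(2-j/J)^+)$. Let $\chi(k):=\chi_j$ for $k\in I_j$, and $\chi(0):=1$.

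If $k\ge1$ and $\chi(k)\ne0$, then $k<4^J$, and so $\zeta_t(k)=E[\pi_k-\pi_k'\mid\mathcal G_t]$. Since $\zeta_t$ is $\mathcal G_t$-measurable and $Y_1(0)=Y_1'(0)=0$, formula \eqref{diff} gives
\[
\sum_j\chi_j^2\langle\zeta^j,\zeta\rangle_*=-E\sum_{0\le k<4^J}\chi(k)^2(\pi_k-\pi_k')\big(Y_1(k)-Y_1'(k)\big).
\]
For these $k$ we have $Y_1(k)=\log\pi_k+\log W$, and similarly for $Y_1'$. Moreover $(\pi_k-\pi_k')(\log\pi_k-\log\pi_k')\ge0$. Both $\pi$ and $\pi'$ have total mass $1$, and $\chi=1$ on $[0,2^J]$. Therefore the right-hand side is at most
\[
E\Big[|\log W-\log W'|\sum_{k>2^J}(\pi_k+\pi_k')\Big]\le Cs_J^{-1/2}\le\frac CJ,
\]
by the Cauchy--Schwarz inequality and Lemma \ref{Wlem}. Lemma \ref{ims} now shows that $\|\chi\zeta\|_*^2\le C/J$.

\smallskip
\emph{Step 4: conclusion.} Let $1\le k\le2^J$. We split $\zeta=\chi\zeta+(1-\chi)\zeta$ in \eqref{diff}. For the first part we use $|(Ku)(k)|\le\sigma_k\langle u,Ku\rangle^{1/2}$. For the second we use Lemma \ref{cov}(i) and \eqref{zeta}. This gives
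\[
\|Y_1(k)-Y_1'(k)\|_2\le\sigma_k\|\chi\zeta\|_*+C\sigma_k\sum_{j>J}(k2^{-j})^\delta,
\]
and the proposition follows with $Y=Y_1$ and $Y'=Y_1'$.
\end{proof}

\subsection{The limiting environment}
Put $V_n^*:=\max_{1\le k\le n}V(k)$, and $\psi(w):=w\log\frac w{w-1}$ for $w>1$.

\begin{prop}\label{limit}
There is a law $\mu_\infty$ for $(V(k))_{k\ge1}$, under which $W_\infty<\infty$ almost surely, with the following property. Suppose that $\sum_k|\lambda^n_k|\sigma_k$ is bounded in $n$ and that $\inf\{k:\lambda_k^n\ne0\}\to\infty$. Then the law of $\big((V(k))_{k\ge1},W_n,V_n^*\big)$ under $\mu_{n,\lambda^n}$ converges to that of $\big((V(k))_{k\ge1},W_\infty,V_\infty^*\big)$ under $\mu_\infty$. Moreover, \eqref{theta} defines a number $\theta\in(0,1)$, and
\begin{equation}\label{psilim}
\mu_{n,\lambda^n}[\psi(W_n)]\longrightarrow1/\theta.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{couple}, for each $m$ the laws of $(V(1),\dots,V(m))$ under $\mu_n$ form a Cauchy sequence for the quadratic Wasserstein distance. The laws under $\mu_{n,\lambda^n}$ have the same limit. These limits are consistent, and they define $\mu_\infty$.

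For $m\le m'\le n$, Lemma \ref{Wlem} gives $\mu_n[1-W_m/W_{m'}]\le C/\sigma_m$. Letting $n\to\infty$ and then $m'\to\infty$, we get $\mu_\infty[1-W_m/W_\infty]\le C/\sigma_m$. So $W_\infty<\infty$ almost surely. By the same lemma, $W_n-W_m\to0$ in $\mu_{n,\lambda^n}$-probability as $m\to\infty$, uniformly in $n\ge m$. Since $\max_{m<k\le n}V(k)\le\log(W_n-W_m)$, the joint convergence follows.

Finally, $1<\psi(w)\le1+\log\frac w{w-1}$ and $W_n-1\ge e^{V(1)}$, so that
\begin{equation}\label{psibd}
1<\psi(W_n)\le2+|V(1)|.
\end{equation}
By \eqref{osc}, the variables $\psi(W_n)$ are uniformly integrable. This proves the last assertions.
\end{proof}

The tilts $\lambda$ were introduced to show that $\psi(W_n)$ is asymptotically independent of the large-scale behaviour of $V$.

\begin{lem}\label{indep}
Fix $r\ge1$. Let $n_1,\dots,n_r$ and $h$ depend on $n$ in such a way that $n_i\to\infty$ and $\sigma_{n_i}=O(h)$. Put $\Xi:=(V(n_1),\dots,V(n_r))/h$. For every bounded continuous function $f$ on $\RR^r$,
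\[
\mu_n\big[(\theta\psi(W_n)-1)f(\Xi)\big]\longrightarrow0.
\]
\end{lem}

\begin{proof}
Fix $z\in\RR^r$. By \eqref{harge} and \eqref{mean}, $\mu_n[e^{\langle z,\Xi\rangle}]$ is bounded in $n$. We can write $\langle z,\Xi\rangle=\langle\lambda^n,V\rangle$ with $\lambda^n$ as in Proposition \ref{limit}. By \eqref{psilim},
\[
\mu_n\big[(\theta\psi(W_n)-1)e^{\langle z,\Xi\rangle}\big]=\mu_n\big[e^{\langle z,\Xi\rangle}\big]\,\mu_{n,\lambda^n}\big[\theta\psi(W_n)-1\big]\longrightarrow0.
\]
The pair $(\psi(W_n),\Xi)$ is tight under $\mu_n$. Let $(\psi_*,\Xi_*)$ be a subsequential limit in law. By uniform integrability, $E[\theta\psi_*e^{\langle z,\Xi_*\rangle}]=E[e^{\langle z,\Xi_*\rangle}]<\infty$ for all $z$. By uniqueness of Laplace transforms, $E[(\theta\psi_*-1)f(\Xi_*)]=0$. This holds for every subsequential limit, which proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{time}}\label{sec:time}

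Translating the environment by one site leaves annealed probabilities unchanged. So from now on we take $e^{-X_k}$ as the mean offspring number in generation $k-1$. The corresponding generating function $f_k$ satisfies $(1-f_k(s))^{-1}=1+e^{X_k}(1-s)^{-1}$. Composition gives the classical formulas
\begin{equation}\label{lf}
E_\omega[Z_n]=e^{-V(n)},\qquad P_\omega[Z_n>j]=\frac1{W_n}\Big(1-\frac{e^{V(n)}}{W_n}\Big)^j,\qquad n\ge1,\ j\ge0.
\end{equation}
In particular $\PP[\mathcal T>n]=q_n$.

The next step is Molchan's telescoping argument \cite{Mol}, in a discrete form close to that of \cite[Section 4]{ADGP}. Put
\[
g_1(w):=\frac1w,\qquad g_2(w):=\log\frac w{w-1},\qquad d_n:=E[g_2(W_n)].
\]
The variable $e^{-V(1)}(W_n-1)$ has the law of $W_{n-1}$, and $E[V(1)]=0$. Hence $d_n=E[\log W_n]-E[\log W_{n-1}]$. Since $0\le\log W_n-\max_{0\le k\le n}V(k)\le\log(n+1)$, we deduce from \eqref{maxV} that
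\begin{equation}\label{sumd}
\sum_{k=1}^nd_k=E[\log W_n]\sim\kappa_H\sigma_n.
\end{equation}
The sequence $(d_n)$ is decreasing, so the monotone density theorem applies. Also $d_n=q_n\mu_n[\psi(W_n)]$. With \eqref{psilim} we obtain
\begin{equation}\label{dq}
d_n\sim H\kappa_H\frac{\sigma_n}n,\qquad q_n\sim\theta H\kappa_H\frac{\sigma_n}n.
\end{equation}
This proves Theorem \ref{time}.\qed

\section{Proof of Theorems \ref{walk} and \ref{size}}\label{sec:walk}

For $h>0$ and $a=1,2$, let
\[
T(h):=\inf\{k\ge1:V(k)\le-h\},\qquad Q_a(h):=E\big[g_a(W_{T(h)})\big].
\]
Since $q_n\to0$, we have $W_\infty=\infty$ $P$-almost surely, and we set $g_a(\infty):=0$. The tails of Theorem \ref{size} will be compared with $Q_1$. As in Section \ref{sec:time}, it is the logarithmic quantity $Q_2$ that can be computed.

\subsection{First passage times and truncated variation}
The partition function in the next proof is essentially that of the random field Ising chain. For independent fields, its relation with the large oscillations of the potential is studied in \cite{CGH,Col}.

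\begin{lem}\label{Q2}
The limit $\gamma_H$ exists in $(0,\infty)$, and $Q_2(h)\sim\gamma_H\,h/b(h)$ as $h\to\infty$.
\end{lem}

\begin{proof}
\emph{Step 1: a continued fraction.} Fix $h$ and $n$. For $0\le k\le n$, put
\[
\mathcal Z_k:=\sum\prod_{i=1}^re^{V(t_i)-V(t_i')-h},\qquad\mathcal C_k:=\sum_{t=k}^ne^{-V(t)-h}\mathcal Z_t,\qquad R_k:=\frac{\mathcal Z_k}{\mathcal C_k}.
\]
The first sum runs over $r\ge0$ and integers $k\le t_1<t_1'\le t_2<\dots\le t_r<t_r'\le n$. We have $\mathcal Z_n=1$, and $\mathcal Z_k=\mathcal Z_{k+1}+e^{V(k)}\mathcal C_{k+1}$ for $k<n$. Hence
\[
\frac1{R_n}=e^{-V(n)-h},\qquad\frac1{R_k}=e^{-V(k)-h}+\frac1{e^{V(k)}+R_{k+1}}\quad(k<n).
\]
For $1\le y\le n$, it follows that
\begin{equation}\label{Rbd}
R_1\le W_y-1+e^{V(y)+h},\qquad\frac1{R_1}\le\frac1{W_y-1}+\sum_{k=1}^ye^{-V(k)-h}.
\end{equation}
The first bound uses $R_k\le e^{V(k)}+R_{k+1}$ and $R_y\le e^{V(y)+h}$. The second follows by backward induction from $k=y$, because $u\mapsto1/(e^{V(k)}+1/u)$ is increasing and $1$-Lipschitz.

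Let $F_n:=E[\log\mathcal Z_0]$, with $F_0=0$. By stationarity $E[\log\mathcal Z_1]=F_{n-1}$, so
\[
F_n-F_{n-1}=E\big[\log(1+1/R_1)\big].
\]
Fix $\eps\in(0,1)$ and put $T_\pm:=T((1\pm\eps)h)$. On $\{T_+\le n\}$, the first bound in \eqref{Rbd} with $y=T_+$ gives
\[
\log(1+1/R_1)\ge g_2(W_{T_+})-e^{-\eps h}e^{-V(1)}.
\]
On $\{T_+>n\}$ we have $g_2(W_{T_+})\le g_2(W_n)$. In the other direction, take $y=T_-\wedge n$ in the second bound. For $k\le y$ we have $e^{-V(k)-h}\le e^{-\eps h}e^{-X_k}$, so
\[
\log(1+1/R_1)\le g_2(W_{T_-})+g_2(W_n)+e^{-\eps h}\sum_{k=1}^ne^{-X_k}.
\]
We take expectations, sum over the horizon and use \eqref{sumd}. With $C$ independent of $n,h,\eps$, this gives
\begin{equation}\label{Fbd}
nQ_2((1+\eps)h)-C\sigma_n-Cne^{-\eps h}\le F_n\le nQ_2((1-\eps)h)+C\sigma_n+Cn^2e^{-\eps h}.
\end{equation}

\smallskip
\emph{Step 2: the scaling limit of $F_n$.} As $V$ is affine between consecutive integers, the supremum defining $D^c(V;n)$ may be restricted to integer times. There are at most $(n+1)^{2r}$ configurations with $r$ pairs. With $h':=h-\log(2(n+1)^2)$, we therefore have
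\[
D^h(V;n)\le\log\mathcal Z_0\le D^{h'}(V;n)+\log2.
\]
Take $n=A\,b(h)$ with $A$ a fixed positive integer. Then $h'/h\to1$, and $V(b(h)\,\cdot)/h$ converges in law to $B_H$ in $C[0,A]$.

The map $(c,f)\mapsto D^c(f;A)$ is continuous on $(0,\infty)\times C[0,A]$. Indeed, it is finite and convex in $c$, and $D^{c+2\eta}(\tilde f;A)\le D^c(f;A)$ whenever $\|f-\tilde f\|_\infty\le\eta$. If $f$ has $\alpha$-H\"older constant $L$, every positive term in the definition has $t_i'-t_i\ge(c/L)^{1/\alpha}$. Thus $D^c(f;A)\le A^{1+\alpha}L(L/c)^{1/\alpha}$, which gives uniform integrability. We conclude that
\[
F_{Ab(h)}/h\longrightarrow\Gamma(A):=E\big[D^1(B_H;A)\big]<\infty.
\]

\smallskip
\emph{Step 3: conclusion.} Divide \eqref{Fbd} by $Ah$, let $h\to\infty$, and then let $\eps\to0$. Since $h/b(h)$ is regularly varying, we get
\[
\frac{\Gamma(A)}A-CA^{H-1}\le\liminf_{h\to\infty}\frac{b(h)}hQ_2(h)\le\limsup_{h\to\infty}\frac{b(h)}hQ_2(h)\le\frac{\Gamma(A)}A+CA^{H-1}
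\]
for every integer $A\ge1$. So $b(h)Q_2(h)/h$ and $\Gamma(A)/A$ converge to the same finite limit. As $\Gamma$ is non-decreasing, $A$ need not be restricted to integers. The limit is positive because $\Gamma(A)\ge A\Gamma(1)>0$ for integer $A$, by stationarity of the increments.
\end{proof}

\subsection{Removing the logarithm}

\begin{lem}\label{Q1}
We have $Q_1(h)\sim\theta\gamma_H\,h/b(h)$ as $h\to\infty$.
\end{lem}

\begin{proof}
Fix $\eps,\eta\in(0,1)$ and an integer $A\ge1$. Write $b=b(h)$, and put $n_i:=i\lceil\eta b\rceil$ for $1\le i\le i_0:=\lceil A/\eta\rceil$. Let $\Upsilon$ be uniform on $[1,1+\eps]$ and independent of $V$. Let $\widetilde T$ be the first $n_i$ with $V(n_i)\le-\Upsilon h$, and $\widetilde T:=\infty$ if there is none. Put $\widetilde Q_a:=E[g_a(W_{\widetilde T})]$.

Thanks to the randomization, $P[\widetilde T=n_i\mid V]$ is a fixed bounded continuous function $f_i$ of $(V(n_1),\dots,V(n_i))/h$. By Lemma \ref{indep} and \eqref{dq},
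\begin{equation}\label{tilde}
\theta\widetilde Q_2-\widetilde Q_1=\sum_{i=1}^{i_0}q_{n_i}\,\mu_{n_i}\big[(\theta\psi(W_{n_i})-1)f_i\big]=o(h/b).
\end{equation}

Since $\widetilde T\ge T(h)$, we have $\widetilde Q_a\le Q_a(h)$. For a bound in the other direction, let $T':=T((1+2\eps)h)$. If $\widetilde T\le T'$, then $g_a(W_{T'})\le g_a(W_{\widetilde T})$. Suppose instead that $T'<\widetilde T$. Then either $T'\le n_1$, or $T'>n_{i_0}$, or $n_i<T'\le n_{i+1}$ for some $1\le i<i_0$. In the last case $V(n_i)>-(1+\eps)h$, so
\[
O_i:=\max_{n_i\le k\le n_{i+1}}|V(k)-V(n_i)|\ge\eps h.
\]
We split the first case according to the block $I_j$ containing $T'$. Since $g_1\le g_2$, we obtain
\begin{align*}
Q_a((1+2\eps)h)-\widetilde Q_a\le d_{n_{i_0}}&+\sum_{i=1}^{i_0-1}E\big[g_2(W_{n_i});\ O_i\ge\eps h\big]\\
&+\sum_{j:\,2^j\le n_1}E\Big[g_2(W_{2^j});\ \max_{0\le k\le2^{j+1}}|V(k)|\ge h\Big].
\end{align*}

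Let $h$ be large. By \eqref{dq}, the first term is at most $CA^{H-1}h/b$. For any event $\mathcal A$, \eqref{psibd} and \eqref{osc} give
\[
E[g_2(W_n);\mathcal A]\le Cq_n\,\mu_n[\mathcal A]^{1/2}.
\]
Let $\mathcal A$ be the event that $V$ oscillates by at least $\eps h$ on a given interval of length $r\le4b$. By \eqref{osc} with $p=16/H$ and \eqref{potter}, we have $\mu_n[\mathcal A]^{1/2}\le C_\eps(r/b)^4$. Also $q_n\le Ch/n$ for $n\le2b$, and $q_{n_i}\le q_{n_1}$. So the two sums are at most
\[
C_\eps\,i_0\,\frac h{\eta b}\,\eta^4+C\sum_{j:\,2^j\le n_1}\frac h{2^j}\Big(\frac{2^j}b\Big)^4\le C_\eps A\eta^2\,\frac hb.
\]
Put $\Delta:=CA^{H-1}+C_\eps A\eta^2$. With \eqref{tilde}, we have shown that
\begin{align*}
Q_1(h)&\ge\theta\,Q_2((1+2\eps)h)-(\Delta+o(1))\,h/b,\\
Q_1((1+2\eps)h)&\le\theta\,Q_2(h)+(\Delta+o(1))\,h/b.
\end{align*}
We apply Lemma \ref{Q2} and let $h\to\infty$, $\eta\to0$, $A\to\infty$ and $\eps\to0$, in this order.
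\end{proof}

\subsection{Upper and lower bounds for the population size}
Let $h:=\log N$ and $\eps\in(0,1)$. Note that the times $T(\cdot)$ are deterministic under $P_\omega$.

For the upper bound, let $L:=\lceil N^{\eps/2}\rceil$ and $y:=T((1-\eps)h)\wedge L$. If the total population exceeds $N$, then $Z_y>0$ or $\sum_{k<y}Z_k>N$. By \eqref{lf} and Markov's inequality,
\[
P_\omega\Big[\sum_jZ_j>N\Big]\le\frac1{W_y}+\frac1N\sum_{k<y}e^{-V(k)}\le\frac1{W_{T((1-\eps)h)}}+\frac1{W_L}+LN^{-\eps}.
\]
Hence
\[
\PP\Big[\sum_jZ_j>N\Big]\le Q_1((1-\eps)h)+q_L+LN^{-\eps}.
\]
The last two terms decay like powers of $N$, so they are $o(h/b(h))$.

For the lower bound, let $T:=T((1+\eps)h)$. If $T<\infty$, then $e^{V(T)}/W_T\le N^{-1-\eps}$, and \eqref{lf} gives $P_\omega[Z_T>N]\ge(1-N^{-\eps})/W_T$. Hence
\[
\PP\Big[\sum_jZ_j>N\Big]\ge\PP\Big[\sup_jZ_j>N\Big]\ge(1-N^{-\eps})\,Q_1((1+\eps)h).
\]

Theorem \ref{size} follows from Lemma \ref{Q1} on letting $N\to\infty$ and then $\eps\to0$. Theorem \ref{walk} follows in turn, because $\tau(-1)=2\sum_jZ_j-1$ and $\log N/b(\log N)$ is slowly varying in $N$.\qed

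\section{Proof of Theorem \ref{pot}}\label{sec:pot}

\subsection{Discrete time}
For a sequence $x=(x_k)$, put
\[
\Pi_n(x):=P[V(k)\le x_k\text{ for }1\le k\le n].
\]
Let $-M\sigma_k\le y_k\le x_k$ for all $k$. Take $\lambda=0$ in Proposition \ref{force}, and move the wall along the segment from $y$ to $x$. The derivative of $\log E[e^{-U(V)}]$ along this segment is $\sum_k(x_k-y_k)\rho_k$, which \eqref{rho} bounds uniformly in $\beta$. We integrate and let $\beta\to\infty$. Since each $V(k)$ has a density, we obtain
\begin{equation}\label{lip}
\Pi_n(y)\ge\Pi_n(x)\exp\Big(-C_M\sum_{j\ge0}\frac1{s_j}\max_{k\in I_j}(x_k-y_k)\Big).
\end{equation}

Now let $x\in\RR$ denote a constant wall, and take $y_k:=x-\sqrt{\sigma_k}\,\one_{\{k\ge m\}}$. By \eqref{lip}, $\Pi_n(y)\ge(1-C\sigma_m^{-1/2})\Pi_n(x)$, with $C$ depending on $x$. On the event defining $\Pi_n(y)$ we have
\[
W_n\le w_m:=1+e^x\Big(m+\sum_{k\ge1}e^{-\sqrt{\sigma_k}}\Big)<\infty.
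\]
So $\Pi_n(y)\le w_mq_n$, and one large value of $m$ gives $\Pi_n(x)\le Cq_n$. For every $m$, it follows that
\[
\mu_n[W_n;\ V_n^*\le x,\ W_n>w_m]\le\frac{\Pi_n(x)-\Pi_n(y)}{q_n}\le C\sigma_m^{-1/2}.
\]
Thus $W_n\one_{\{V_n^*\le x\}}$ is uniformly integrable under $\mu_n$. By Proposition \ref{limit},
\[
\frac{\Pi_n(x)}{q_n}=\mu_n[W_n;\ V_n^*\le x]\longrightarrow\tilde c(x):=\mu_\infty[W_\infty;\ V_\infty^*\le x]<\infty
\]
whenever $x$ is not an atom of $V_\infty^*$.

By \eqref{lip}, the functions $x\mapsto\log\Pi_n(x)$ are Lipschitz on each compact interval, uniformly in $n$. So $\tilde c$ has no jumps, and the convergence holds for every $x$. Since $\tilde c(x)>0$ for large $x$, the same Lipschitz bound shows that $\tilde c$ is positive everywhere. By \eqref{dq}, part (i) holds with $c(x)=\theta H\kappa_H\tilde c(x)$.

\subsection{Continuous time}
Let $V(k)=B_H(k)$ for $k\in\ZZ$. We regard $\mu_n$ as a measure on the space carrying the whole path $B_H$, and we put $\overline B_n:=\max_{[0,n]}B_H$.

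By scaling and continuity, Lemma \ref{cov}(i) holds for increments of $B_H$ over real intervals. The proof of \eqref{mean} then gives $|\mu_n[B_H(t)-B_H(s)]|\le C|t-s|^H$ for all real $s,t$. With \eqref{harge} and Kolmogorov's criterion, the laws of $B_H$ under $\mu_n$ are tight in $C[0,\infty)$. Their finite-dimensional distributions converge, because finitely many positive real times can be added to $\Lambda$ in the proof of Proposition \ref{couple}. The drift $\zeta$ remains supported on the integers, and the added times enter only in Step 4. So these laws converge in $C[0,\infty)$.

Next we show that large times do not contribute to $\overline B_n$. Let $O_k:=\max_{k\le t\le k+1}|B_H(t)-B_H(k)|$. Apply \eqref{harge} to finite sets of times, and use monotone convergence, Fernique's theorem and the bound on the means. This gives $\mu_n[e^{cO_k^2}]\le C$ for all $k$ and $n$. Therefore
\[
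\mu_n\Big[\max_{k\in I_j}O_k>\tfrac14\log s_j\Big]\le C2^je^{-cj^2}.
\]
Suppose that $W_n\le s_j^{1/4}$ and that $V(k)>-\frac14\log s_j$ for some $k\in I_j$ with $k\le n$. Then $e^{V(k)}/W_n\ge s_j^{-1/2}$. By \eqref{rho} and Markov's inequality, this event has $\mu_n$-probability at most $Cs_j^{-1/2}$. Summing over $j\ge j_0$, we get, for $n\ge2^{j_0}$,
\[
\mu_n\big[\overline B_n>\overline B_{2^{j_0}}\big]\le\mu_n\big[W_n>s_{j_0}^{1/4}\big]+C\sum_{j\ge j_0}\big(s_j^{-1/2}+2^je^{-cj^2}\big).
\]
By Lemma \ref{Wlem}, the right-hand side tends to $0$ as $j_0\to\infty$, uniformly in $n$.

Consequently, under $\mu_n$ the pair $(W_n,\overline B_n)$ converges in law to a pair $(W_\infty,\overline B_\infty)$ of finite random variables. Choose $x>0$ which is not an atom of $\overline B_\infty$ and which satisfies $\overline B_\infty\le x$ with positive probability. Since $\overline B_n\ge V_n^*$, the variables $W_n\one_{\{\overline B_n\le x\}}$ are uniformly integrable under $\mu_n$. Hence
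\[
\frac{P[\overline B_n\le x]}{q_n}=\mu_n[W_n;\ \overline B_n\le x]
\]
converges to a limit in $(0,\infty)$. By \eqref{dq}, $P[\overline B_n\le x]$ is equivalent to a positive multiple of $n^{H-1}$. Monotonicity extends this to real horizons, and self-similarity gives $P[\overline B_T\le1]=P[\overline B_{x^{1/H}T}\le x]$. This proves part (ii).\qed

\end{document}
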